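\documentclass[reprint,amsmath,amssymb,aps,prb]{revtex4-2}
\usepackage{amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\hd}{h_{\tt d}}
\newcommand{\hm}{h_{\max}}
\newcommand{\Prob}{\mathbb{P}}

\begin{document}

\title{Macroscopic overhangs at isotropic depinning for arbitrarily weak pins}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a thin domain wall at its depinning threshold in an isotropic two-dimensional medium is fractal and has overhangs on the scale of the sample. The wall is driven by curvature through a smooth random-bond landscape and a Poisson set of point pins, which may be arbitrarily weak and dilute. In a sample of side $L$, the mean overhang size is smaller than $\epsilon L$ with probability at most $Ce^{-c/\epsilon}$. The number of branches of the wall grows at least as $L^{\delta}$, and its box dimension is at least $1+\delta$, with $\delta>0$. Below the threshold $\hd$, the overhangs of every pinned wall grow at least as $1/(\hd-h)$. In particular, single-valued walls depin at a field that stays below $\hd$ by a finite amount as $L\to\infty$. There is therefore no self-affine critical phase at any pin strength.
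\end{abstract}

\maketitle

A domain wall in a disordered film stays at rest until the applied field reaches a threshold $\hd$. The standard theory of this transition treats the wall as an elastic line with a single-valued displacement $u(x)$~\cite{Kardar}. In one dimension that theory is not self-consistent. Its roughness exponent at threshold, $\zeta\approx1.25$~\cite{Ferrero}, exceeds one, so the slopes that were assumed small grow with the size of the system.

Kolton, Ferrero and Rosso~\cite{KFR} studied what happens when the assumption is dropped. They computed critical configurations of a two-dimensional Ginzburg-Landau field with random-bond disorder of strength $\Delta$. They found elastic behavior below a length $l_{\tt o}\sim\Delta^{-2.2}$ and overhangs above it. At the strong disorder $\Delta=1$, they measured an overhang size proportional to the sample size $L$. Extrapolating, they proposed that the critical wall is self-similar at large scales for every $\Delta$.

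Weak disorder is the hard case for this proposal, because $l_{\tt o}$ then exceeds any size that can be simulated. The presence of overhangs would not settle it either, since rare defects could put small overhangs on a wall that remains directed at large scales. The question is thus: {\it does the critical wall lose its direction on every large scale, however weak the pinning?}

Here we prove that it does, for a thin wall in a medium that contains point pins. The proof covers all pin strengths and densities, and a smooth random-bond background of any amplitude. It also gives information that the simulations did not provide: exponential tail bounds, a lower bound on the fractal dimension, a rate for the growth of overhangs as $h\to\hd$, and a finite gap between $\hd$ and the threshold of single-valued walls. We do not treat the diffuse Ginzburg-Landau wall itself, and we do not obtain the exponent of $l_{\tt o}$.

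Earlier work on the question was numerical or heuristic. Simulations of fluid invasion indicated a transition between compact and percolative growth~\cite{Cieplak}. Drossel and Dahmen~\cite{Drossel} argued that in the planar random-field Ising model such a change is only a crossover. Grassberger~\cite{Grassberger} conjectured that critically pinned lines in isotropic media always belong to the percolation class. Fractal shapes have also been proposed for dislocations among point obstacles~\cite{Sevillano}. Rigorous work on curvature-driven walls has established pinning at small fields~\cite{DDS}, the scaling of the threshold for strong obstacles~\cite{CDO}, and homogenization and a criterion for ballistic motion~\cite{FI}. These papers do not describe the wall at threshold.

Section~\ref{sec:model} defines the model. Section~\ref{sec:method} shows how to join two pinned walls at a corner, and derives a finite-size criterion for pinning. In Sec.~\ref{sec:results} we state the theorem, locate the critical field (Sec.~\ref{sec:hd}) and analyze the critical configurations (Sec.~\ref{sec:configs}). Section~\ref{sec:conclusions} concludes. The appendix controls very weak and very strong fields.

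\section{Model}
\label{sec:model}

The wall is an oriented curve. The $+$ phase, favored by the field $h$, lies on its left. The unit normal $\mathbf n$ points to the right, and the curvature $\kappa$ is positive when the wall turns left. The energy is $\int\sigma\,ds$ minus $h$ times the area of the $+$ phase, where $\sigma(\mathbf r)$ is the local tension. The normal velocity is therefore proportional to
\begin{equation}
h-\sigma\kappa-\mathbf n\cdot\nabla\sigma .
\label{eq:force}
\end{equation}
No small-slope expansion is made.

The disorder has two independent parts. Small defects act as point pins, as in the model of Foreman and Makin~\cite{Foreman}. They form a Poisson process, and we choose the unit of length so that its density is one. A pin can hold a corner at which the wall turns right by at most a breaking angle $\theta\in(0,\pi)$. Weak pins have small $\theta$.

Extended defects modulate the tension:
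\begin{equation}
\ln\sigma(\mathbf r)=\Delta{\sum_i}'\xi_i\,g\!\left(\frac{\mathbf r-\mathbf r_i}{R_i}\right).
\end{equation}
Here $g$ is a smooth radial bump supported in the unit disk, and the $\mathbf r_i$ form a Poisson process of any density. The $\xi_i$ are independent and uniform in $[-1,1]$. The radii $R_i$ are independent, with a density that has compact support in $(0,\infty)$ and a Lipschitz square root. The prime omits every disk that meets more than a fixed number of others. Any $\Delta\geq0$ is allowed. We use three properties of this disorder.

(D1) There is a constant $K$ with $1/K\le\sigma\le K$ and $|\nabla\sigma|\le K$.

(D2) The law is invariant under translations and rotations. Regions farther apart than a constant $r_0$ are independent.

(D3) Shrink the medium by a factor $\lambda\in[1,2]$. Inside a disk of radius $R\geq r_0$, this changes the probability of any event by at most $C(\lambda-1)R$.

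Property (D3) holds because the total variation distance between Poisson processes with intensities $\nu$ and $\nu'$ is at most $\|\sqrt\nu-\sqrt{\nu'}\|_2$. Throughout, $c$ and $C$ denote positive constants that depend only on the law of the disorder and on $\theta$. Their values may change from line to line.

A {\it wall at rest} is a simple curve made of finitely many smooth arcs on which (\ref{eq:force}) vanishes, with corners held by pins. It is convenient to work with curves that block the motion instead. A {\it barrier} at field $h$ is a simple curve, made of finitely many analytic arcs, such that
\begin{equation}
\sigma\kappa+\mathbf n\cdot\nabla\sigma>h
\label{eq:barrier}
\end{equation}
on each closed arc. At each corner, the opening angle on the $+$ side must be at most $\pi$, or at most $\pi+\theta$ if the corner is at a pin. Thus left turns are free, while right turns need a pin.

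Barriers are the stationary supersolutions of the motion, and by the no-passing rule a wall cannot cross them~\cite{Middleton,DDS}. A wall at rest at field $h'$ is a uniform limit of barriers at any field $h<h'$. To see this, approximate each arc in $C^2$ by a polynomial arc with the same endpoints and end tangents. Barriers have two further properties.

(B1) A barrier remains one if the field is lowered, if pins are added, or if pins that do not lie on it are removed.

(B2) Suppose that finitely many barriers bound overlapping $-$ regions. Then their {\it envelope}, the boundary of a component of the remaining $+$ region, is a barrier.

For (B2), the envelope is simple because a union of overlapping closed Jordan regions has no cut point. It has finitely many arcs by analyticity. Its opening angle at a point is at most that of each barrier through that point.

A sample of side $L$ has $L$-periodic disorder in both directions. A curve is {\it winding} if it goes once around the cylinder $0\le x<L$ with the $+$ phase below it. The critical field of the sample is
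\begin{equation}
\hd=\sup\{h:\ \text{there is a winding barrier at field }h\}.
\end{equation}
A {\it critical configuration} is a winding wall at rest at $\hd$, or at a field arbitrarily close to it. Pinch-off loops left behind the wall are not counted as part of it.

For a winding curve and a length $a$, let $m_a(x)$ be the largest number of its points with abscissa $x$ that are at mutual distance at least $a$. Let $u_{\max}(x)$ and $u_{\min}(x)$ be the heights of its top and bottom points at $x$. We study
\begin{equation}
\bar m_a=\frac1L\int_0^L m_a\,dx,\qquad
U=\frac1L\int_0^L(u_{\max}-u_{\min})\,dx .
\end{equation}
Thus $\bar m_a$ is the mean number of branches at resolution $a$, and $U$ is the mean overhang size. (Reference~\cite{KFR} uses the standard deviation of the branch heights instead of their range.) A single-valued wall has $\bar m_a=1$ and $U=0$, however rough it is.

\section{Method}
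\label{sec:method}

The idea is that long straight barriers cannot be likely at threshold. If they were, they could be assembled into a barrier that survives at a higher field.

The difficulty is that two crossing barriers can be joined for free only by a left turn. A barrier that avoids the weak places of a large sample must also turn right, and weak pins allow only small right turns. We show that a right-angle turn nevertheless has a probability cost that does not depend on the scale.

A {\it tube} of size $w$ is a rectangle of length $kw$ and width $2w$, open along its long sides. The constant $k\geq14$ is fixed in Lemma~\ref{lem:criterion}. Let $p_h(w)$ be the probability that a barrier at field $h$ crosses the tube lengthwise in a given direction. By (D2), it does not depend on the position or orientation of the tube. Set $\hm=K(1+2\pi)$. We always take $w\geq w_0$, where $w_0>\max(4,r_0)$ is fixed in the appendix.

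\subsection{Rings of weak pins}

Around each $z\in\mathbb Z^2$, place $J$ disjoint disks of area $s<1$ at the vertices of a regular $J$-gon of circumradius $2$. Suppose that each disk contains a pin, and select one pin in each. Join these pins clockwise by short circular arcs that bend left with curvature $\kappa_0=K(\hm+K)+1$. By (D1), the arcs satisfy (\ref{eq:barrier}) for all $h\le\hm$.

The right turn at each pin is close to $(2\pi+4\pi\kappa_0)/J$. Fix $J$ large and then $s$ small, so that this turn is always less than $\theta$. We obtain a closed barrier, which we call a {\it ring}. It bounds a closed $-$ region $P$ with
\begin{equation}
B(z,1)\subset P\subset B(z,3),
\end{equation}
where $B(z,r)$ is the open disk of center $z$ and radius $r$. Rings join barriers as follows.

(B3) Suppose that one barrier ends on $\partial P$ and another starts on $\partial P$. Suppose that they are disjoint and otherwise lie outside $P$. Then, linked by the clockwise arc of $\partial P$, they form a barrier.

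Indeed, at both junctions the opening angle is part of the exterior angle of $P$.

\subsection{Joining two barriers}

Let $Q$ be the square $[-2w,(k-2)w]^2$. A {\it corner barrier} runs from the right side of $Q$ to its top side inside the L-shaped region
\begin{equation}
\{(x,y)\in Q:\ |\min(x,y)|\le2w\}.
\end{equation}
It makes a macroscopic right turn.

The next proof uses a local modification with a bounded number of preimages. This device comes from the gluing lemma for percolation on slabs~\cite{DST}. What is specific here is the way the modified place is identified.

\begin{lemma}
\label{lem:glue}
There is $q>0$, independent of $k$, $w$ and $h$, with the following property. If $h\le\hm$ and $p_h(w)\geq3/4$, then a corner barrier exists with probability at least $q$.
\end{lemma}

\begin{proof}
Call a barrier {\it horizontal} if it crosses $Q$ from right to left within $|y|<w$. Call it {\it vertical} if it crosses $Q$ from bottom to top within $|x|<w$. In both cases we require that it meet $\partial Q$ only at its endpoints. Let $\mathcal B$ be the event that both kinds exist, so that $\Prob(\mathcal B)\geq1/2$. Let $\mathcal A$ be the event that a corner barrier exists.

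{\it The modification.} For a horizontal barrier $\alpha$, let $Y(\alpha)$ be the set of $z\in\mathbb Z^2$ such that $B(z,1)$ meets the part of $Q$ below $\alpha$. There are finitely many such sets. By (B2), some $\alpha$ has $Y(\alpha)$ contained in all the others. We call such an $\alpha$ {\it lowest}.

For a medium $\omega\in\mathcal B\setminus\mathcal A$, choose a lowest $\alpha$ and a vertical barrier $\beta$. Let $v$ be the last point of $\beta$ on $\alpha$, and let $z$ be a lattice point nearest to $v$. Then $v\in B(z,1)$ and $z\in Y(\alpha)$. Let $I$ be the set of empty disks among the $J$ disks around $z$. Add one pin to each of them. This creates a ring $\partial P$ that passes through all the added pins.

Let $N$ be the part of $\beta$ after its last visit to $P$. It comes after $v$, so it lies strictly above $\alpha$. Follow $\alpha$ until its first visit to $P$, then the ring, and then $N$. By (B3), this is a corner barrier.

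Let $G_{z,I}\subset\mathcal B\setminus\mathcal A$ be the event that the choices are $z$ and $I$. Let $G'_{z,I}\subset\mathcal A$ be the set of media obtained from it by the modification. A disk of area $s$ is $s$ times as likely to contain exactly one pin as to contain none. Hence
\begin{equation}
\Prob(G'_{z,I})=s^{|I|}\,\Prob(G_{z,I})\geq s^J\,\Prob(G_{z,I}).
\label{eq:cost}
\end{equation}

{\it Identifying the place.} We claim that no medium $\omega'$ lies in both $G'_{z_1,I_1}$ and $G'_{z_2,I_2}$ when $|z_1-z_2|>6$.

Suppose that one does. For $i=1,2$, let $\omega_i\notin\mathcal A$ be the medium before the modification, with its objects $\alpha_i$, $P_i$ and $N_i$. The regions $P_1$ and $P_2$ are disjoint, and $\omega_i$ differs from $\omega'$ only by pins on $\partial P_i$. Therefore the ring $\partial P_1$ is present in $\omega_2$, and $\partial P_2$ is present in $\omega_1$. Also, by (B1), a barrier of $\omega'$ that avoids $P_i$ is a barrier of $\omega_i$.

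Let $\alpha_*$ be the lower envelope of $\alpha_1$ and $\alpha_2$. It is a horizontal barrier of $\omega'$, and both $N_1$ and $N_2$ lie strictly above it.

First, $\alpha_*$ meets each $P_i$. Otherwise it is a barrier of $\omega_i$. The connected set $P_i$ contains the starting point of $N_i$, so it lies entirely above $\alpha_*$. Then $z_i\notin Y(\alpha_*)$, although $z_i\in Y(\alpha_i)$. This is impossible because $\alpha_i$ is lowest in $\omega_i$.

By symmetry, we may assume that $\alpha_*$ reaches $P_1$ before $P_2$. Follow $\alpha_*$ until its first visit to $P_1$, then $\partial P_1$, and then $N_1$. This is a corner barrier of $\omega'$. Since $\omega_2\notin\mathcal A$, it must meet $P_2$, and it can do so only along $N_1$.

Thus $P_2$ contains a point of $N_1$, which is above $\alpha_1$. It also contains a point of $\alpha_*$, which is on or below $\alpha_1$. Being connected, $P_2$ meets $\alpha_1$. Now follow $\alpha_1$ until its first visit to $P_2$, then $\partial P_2$, and then $N_1$ from its last visit to $P_2$. All three parts are barriers of $\omega_1$. By (B3) they form a corner barrier, which contradicts $\omega_1\notin\mathcal A$. The claim follows.

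Each medium therefore lies in at most $13^2\,2^J$ of the events $G'_{z,I}$. Summing (\ref{eq:cost}) gives
\begin{equation}
\Prob(\mathcal B\setminus\mathcal A)\le169\,(2/s)^J\,\Prob(\mathcal A).
\end{equation}
We may take $q=\frac12[1+169\,(2/s)^J]^{-1}$.
\end{proof}

\subsection{A finite-size criterion}

We now assemble corners into a winding barrier. The second step below is the Lipschitz percolation argument of Ref.~\cite{Lipschitz}, which was applied to pinning in Ref.~\cite{DDS}.

\begin{lemma}
\label{lem:criterion}
One can choose $k$, independently of $w_0$, so that the following holds. If $h\le\hm$ and $p_h(w)\geq3/4$ for some $w\geq w_0$, then
\begin{equation}
\Prob(\hd\geq h)\geq1-Ce^{-cL/w}.
\end{equation}
\end{lemma}

\begin{proof}
Put $b=kw/4$ and rotate the picture by $45^\circ$. Since $k\geq14$, a corner barrier contains an arc that crosses the strip $|x|\le2b$ from right to left inside the V-shaped band $\big|y-|x|\big|<3w$.

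Translates of this band by multiples of $8w$ in the $y$ direction are independent. If $k=400n_*$, then $n_*$ of them fit in the wider band
\begin{equation}
|x|\le2b,\qquad\big|y-|x|\big|<b/8 .
\label{eq:band}
\end{equation}
By Lemma~\ref{lem:glue}, this band fails to be crossed with probability at most $\eta=(1-q)^{n_*}$.

We may assume that $n_L=\lfloor L/b\rfloor$ is large, since otherwise the bound is trivial. For $i$ modulo $n_L$ and $0\le j\le n_L$, translate the band (\ref{eq:band}) by $(iL/n_L,\,jb/4)$. Call the site $(i,j)$ {\it open} if its band is crossed, and {\it closed} otherwise. The range of dependence between sites is bounded by a numerical constant. Hence any $t$ given sites are all closed with probability at most $\eta^{t/C_0}$, where $C_0$ is numerical.

Consider paths that start in the row $j=0$. They may step from $(i,j)$ to $(i,j+1)$ if $(i,j)$ is closed. They may always step to $(i\pm1,j-1)$ if $j\geq1$. If the row $n_L$ can be reached, it is reached by a self-avoiding path of some length $t\geq n_L$. At least half of its steps go up, from distinct closed sites. This has probability at most
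\begin{equation}
n_L\sum_{t\geq n_L}3^t\,\eta^{t/(2C_0)} .
\end{equation}
Fix $n_*$, and thus $k$, so that $3\eta^{1/(2C_0)}\le1/2$. The bound is then at most $Ce^{-cL/w}$.

Otherwise, let $j(i)$ be the highest reachable row in column $i$. The site $(i,j(i))$ is open, and $|j(i+1)-j(i)|\le1$. Take the barrier $\gamma_i$ that crosses its band, and regard the part of its strip above $\gamma_i$ as a $-$ region.

Measure heights from the apex of this band. The right end of $\gamma_i$ has height at least $2b-b/8$. At the same abscissa, the band of $\gamma_{i+1}$ has height at most $b/4+b+b/8$, which is smaller. The same holds on the left. So the vertical sides of each $-$ region lie in the interior of the neighboring regions. By (B2), the lower envelope of the $\gamma_i$ is a winding barrier.
\end{proof}

\section{Results}
\label{sec:results}

Our main result is the following.

\begin{theorem}
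For every $\theta\in(0,\pi)$ and $\Delta\geq0$ there are $\delta,c,C>0$ such that, for all $L$ and all $W\geq1$, the following holds with probability at least $1-Ce^{-cL/W}$. Every winding barrier at the field $\hd-c/W$, and every winding wall at rest at a higher field, satisfies
\begin{equation}
\bar m_a\geq c\,(W/a)^{\delta}\qquad\text{for all }1\le a\le W .
\label{eq:main}
\end{equation}
\end{theorem}

The length $W$ is a free parameter. We may assume that $W$ and $L/W$ exceed large constants. Otherwise the statement is trivial after adjusting $c$ and $C$, since $\bar m_a\geq1$. Events on the scale $W$ then have the same law in the sample as in the plane.

In Sec.~\ref{sec:hd} we find a field below $\hd$ at which tube crossings are not too likely on any scale up to $W$. In Sec.~\ref{sec:configs} we deduce (\ref{eq:main}) and its consequences.

\subsection{Critical Field}
\label{sec:hd}

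Define the deterministic field
\begin{equation}
h_W=\sup\{h:\ p_h(w)\geq\tfrac34\text{ for some }w\in[w_0,W]\}.
\end{equation}
The appendix shows that $h_0\le h_W\le\hm$, with $h_0>0$ independent of $W$. The next lemma uses a change of measure of the kind introduced by Chayes, Chayes, Fisher and Spencer~\cite{CCFS}.

\begin{lemma}
\label{lem:field}
There is a deterministic field $h_-$ such that
\begin{gather}
\Prob(\hd\geq h_-+c/W)\geq1-Ce^{-cL/W},\label{eq:below}\\
p_{h_-}(w)\le7/8\qquad\text{for all }w\in[2w_0,W].\label{eq:tubes}
\end{gather}
\end{lemma}

\begin{proof}
Let $\lambda=1+c_1/W$. By (D3), we can choose $c_1$ so that shrinking the medium by $\lambda$ changes the probability of any event in a tube of size at most $W$ by at most $1/8$. Set $h_-=\lambda^{-1/2}h_W$.

Shrinking multiplies $\kappa$ and $\nabla\sigma$ by $\lambda$ and preserves angles. It therefore turns a barrier at field $h$ into a barrier at field $\lambda h$. If $p_{h_-}(w)>7/8$ for some $w\in[2w_0,W]$, then $p_{\lambda h_-}(w/\lambda)\geq3/4$. This contradicts $\lambda h_->h_W$, and proves (\ref{eq:tubes}).

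By the definition of $h_W$, there are a field $h_+\in[\lambda^{-1/4}h_W,\,h_W]$ and a size $w\in[w_0,W]$ with $p_{h_+}(w)\geq3/4$. Since $h_W\geq h_0$, we have $h_+-h_-\geq c/W$. Lemma~\ref{lem:criterion} gives (\ref{eq:below}).
\end{proof}

On the event in (\ref{eq:below}), every barrier at the field $\hd-c/W$ is a barrier at $h_-$. It remains to study barriers at $h_-$.

\subsection{Critical Configurations}
\label{sec:configs}

Aizenman and Burchard~\cite{AB} showed that random curves with sparse straight runs have dimension larger than one. We adapt their hierarchical construction of separated subarcs. We give the full argument, because we need exponential tails and the width of each subarc.

\subsubsection{Straight runs}

Let $M$ be a large integer, and set
\begin{equation}
\ell_n=2w_0M^{n+1/4},\qquad w_n=\ell_nM^{-1/4}.
\end{equation}
We consider only levels $n\geq0$ with $\ell_n\le W$. Until $M$ is fixed, after (\ref{eq:chains}), the constants do not depend on it.

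An {\it $n$-arc} is a barrier at field $h_-$ with one endpoint at a point $v$, called its center. It stays within distance $\ell_n$ of $v$, and its other endpoint is at distance exactly $\ell_n$. It is {\it bent} if it does not fit in any strip of width $w_n$.

Fix a point $z$, and consider the $n$-arcs centered within distance $\ell_n$ of it. Such an arc, if it is not bent, crosses lengthwise one member of a fixed family of rectangles of length $\ell_n/4$ and width $2w_n$. It is enough to resolve directions to order $w_n/\ell_n$ and transverse positions to order $w_n$, so the family has at most $CM^{1/2}$ members.

Each rectangle contains at least $cM^{1/4}$ tubes of size $w_n$, placed end to end with gaps of length $w_n>r_0$. Their crossings are independent. By (\ref{eq:tubes}), all these $n$-arcs are bent except on an event of probability at most
\begin{equation}
\eta_M=CM^{1/2}e^{-cM^{1/4}}.
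\label{eq:straight}
\end{equation}

\subsubsection{Fractal dimension}

Call an $n$-arc {\it rich} if, for every $j\le n$, it contains $(M+1)^{n-j}$ bent $j$-arcs at mutual distance at least $\ell_j/M$. Call a site $z\in\ell_n\mathbb Z^2$ {\it good} if every $n$-arc centered within distance $\ell_n$ of $z$ is rich, and {\it bad} otherwise. This depends only on the disorder within distance $2\ell_n$ of $z$. Let $\varepsilon_n$ be the probability that a site of level $n$ is bad.

\begin{lemma}
\label{lem:rich}
If $M$ is large, then $\varepsilon_n\le2\eta_M$ at every level.
\end{lemma}

\begin{proof}
A bent $0$-arc is rich, so $\varepsilon_0\le\eta_M$. We show that
\begin{equation}
\varepsilon_{n+1}\le\eta_M+CM^4\varepsilon_n^2,
\label{eq:recursion}
\end{equation}
which gives the lemma by induction.

Write $\ell=\ell_n$ and $d=\ell/M$, and fix a site $z$ of level $n+1$. Suppose that all $(n+1)$-arcs centered within $M\ell$ of $z$ are bent. Suppose also that the bad sites of level $n$ within $3M\ell$ of $z$ are all within $10\ell$ of each other. By (\ref{eq:straight}) and independence, these assumptions fail with probability at most the right side of (\ref{eq:recursion}). We show that they make $z$ good.

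Let $\gamma$ be one of these $(n+1)$-arcs, traversed from its center $v$ to its other endpoint $v'$. We select pieces $\gamma_1,\gamma_2,\dots$ of $\gamma$ as follows. The piece $\gamma_1$ is the initial $n$-arc centered at $v$. Given $\gamma_1,\dots,\gamma_i$, take the first point of $\gamma$ at distance $\ell+d$ from their union. Follow $\gamma$ backward from this point until first reaching distance $\ell$ from it. This $n$-arc is $\gamma_{i+1}$. Stop when there is no such point.

The pieces are at mutual distance at least $d$, so the selection ends. Every point of $\gamma_{i+1}$ is within $\ell+d$ of an earlier piece. Every point of $\gamma$ is within $\ell+d$ of some piece. So from any point of $\gamma$ we can reach $\gamma_1$ by hops of length at most $\ell+d$, which land in pieces of decreasing index.

Since $\gamma$ is bent, it has a point $v''$ at distance more than $w_{n+1}/2$ from the line through $v$ and $v'$. Make one chain of hops from $v'$ to $\gamma_1$. Make another from $v''$, and stop it when it first lands in a piece used by the first chain. Two extra links, of length at most $2\ell$ each, join the second chain to the first and the first to $v$. The result is a tree with three legs, ending at $v$, $v'$ and $v''$. Apart from the junction of the two chains, its landing points lie in distinct pieces.

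The sum of the distances from any point to $v$, $v'$ and $v''$ is at least half the perimeter of their triangle. This is at least
\begin{equation}
\tfrac12\Big(M\ell+\sqrt{M^2\ell^2+w_{n+1}^2}\Big)\geq\ell\Big(M+\tfrac16\sqrt M\Big).
\end{equation}

All pieces that are not rich lie in one disk of radius $12\ell$. On each leg, replace the part between the first and last landing in this disk by a single link. If $n_r$ is the number of rich pieces, the three legs now have total length at most $n_r(\ell+d)+C\ell$. Hence, for large $M$,
\begin{equation}
n_r\geq\frac{M+\sqrt M/6-C}{1+1/M}\geq M+1 .
\end{equation}

For each $j\le n$, these pieces supply $(M+1)^{n+1-j}$ bent $j$-arcs. They have the required separation because $d\geq\ell_j/M$. For $j=n+1$ we use $\gamma$ itself. So $\gamma$ is rich.
\end{proof}

\begin{proof}[Proof of the Theorem]
Let $n$ be the largest level with $\ell_n\le W$. Tile the plane by squares centered at the sites of level $n$. Lift a winding barrier to the plane so that it has a point in $[0,L)^2$, and follow it from there until it reaches distance $L/4$. It visits a self-avoiding chain of $t=\lfloor L/(10\ell_n)\rfloor$ squares, with consecutive squares sharing at least a corner.

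There are at most $C(L/\ell_n)^2\,8^t$ such chains. In each one, select by a fixed rule $\lceil t/C_0\rceil$ sites at mutual distance at least $10\ell_n$, where $C_0$ is a numerical constant. Their states are independent. By Lemma~\ref{lem:rich}, the probability that half of the selected sites of some chain are bad is at most
\begin{equation}
C(L/\ell_n)^2\,8^t\big(2\sqrt{2\eta_M}\,\big)^{t/C_0}.
\label{eq:chains}
\end{equation}
Fix $M$ so large that this is at most $Ce^{-cL/W}$.

Outside this event, every winding barrier at $h_-$ contains at least $cL/\ell_n$ rich $n$-arcs at mutual distance at least $\ell_n$. For each $j\le n$ it therefore contains at least
\begin{equation}
c\,(L/\ell_n)(M+1)^{n-j}
\end{equation}
bent $j$-arcs at mutual distance at least $\ell_j/M$. A bent $j$-arc does not fit in a vertical strip of width $w_j$. Its projection on the $x$ axis thus has length at least $\ell_j/M$.

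Given $a\geq1$, let $j\geq0$ be the smallest integer with $\ell_j/M\geq a$, so that $\ell_j\le Ca$. If $j>n$, then $W/a\le C$ and (\ref{eq:main}) is trivial. Otherwise $m_a(x)$ is at least the number of our $j$-arcs whose projection contains $x$. Integrating over $x$,
\begin{equation}
\bar m_a\geq c\,\frac{\ell_j}{\ell_n}(M+1)^{n-j}
=c\left(\frac{\ell_n}{\ell_j}\right)^{\delta},
\end{equation}
with $\delta=\ln(1+1/M)/\ln M$. Since $\ell_n>W/M$, this is (\ref{eq:main}). Together with (\ref{eq:below}), it proves the theorem for barriers.

A wall at rest at a higher field is a uniform limit of such barriers. Points at mutual distance at least $a$ remain so in the limit, so $m_a(x)$ for the wall is at least the upper limit of its values for the barriers. These values are uniformly bounded. Fatou's lemma then gives (\ref{eq:main}) for the wall.
\end{proof}

Take $W=\epsilon L$. With probability at least $1-Ce^{-c/\epsilon}$, a critical configuration visits at least
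\begin{equation}
(L/a)\,\bar m_a\geq c\,\epsilon^{\delta}(L/a)^{1+\delta}
\end{equation}
boxes of side $a$, for all $1\le a\le\epsilon L$. Its box dimension over this range is thus at least $1+\delta$.

On the same event, its mean number of branches is at least $c(\epsilon L)^\delta$, and its length is at least $L$ times this number. The integral of the unit tangent $\mathbf t$ along the wall has modulus $L$. The average of $\mathbf t$ over arc length therefore obeys
\begin{equation}
|\langle\mathbf t\rangle|\le C(\epsilon L)^{-\delta}.
\end{equation}
The orientational order of the wall vanishes as a power of the sample size.

\subsubsection{Overhang size}

At each abscissa, $u_{\max}-u_{\min}\geq a(m_a-1)$. Choose $a=c_2W$, with $c_2$ so small that the right side of (\ref{eq:main}) is at least $2$. Then, for $W\geq1/c_2$, all the walls covered by the theorem satisfy
\begin{equation}
U\geq c_2W .
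\label{eq:U}
\end{equation}
Three choices of $W$ give three conclusions.

{\it Overhangs are macroscopic.} Take $W=\epsilon L/c_2$, with $\epsilon L\geq1$. For critical configurations,
\begin{equation}
\Prob(U<\epsilon L)\le Ce^{-c/\epsilon}.
\end{equation}
Reference~\cite{KFR} observed linear growth of the overhang size at one strong disorder. Here it holds at every pin strength, and with probability close to one.

{\it Overhangs grow as the threshold is approached.} Let $\tau>0$ be small, and take $W$ proportional to $1/\tau$. With probability at least $1-Ce^{-c\tau L}$, every winding wall at rest at a field $h\geq\hd-\tau$ has
\begin{equation}
U\geq c/\tau .
\end{equation}
If $U$ diverges as $(\hd-h)^{-\nu}$, then $\nu\geq1$. This is consistent with the percolation value $4/3$.

{\it Single-valued walls miss the threshold.} Take $W=1/c_2$. With probability at least $1-Ce^{-cL}$, no single-valued winding wall is at rest at any field above $\hd-c$. The overhangs therefore raise the critical field by an amount that does not vanish as $L\to\infty$. In particular, the probability $\rho$ that the critical configuration has an overhang satisfies
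\begin{equation}
1-\rho\le Ce^{-cL}.
\end{equation}

Small samples behave differently. For $\Delta=0$ and $h>0$, a winding wall at rest has zero total turning, and it turns right only at pins. If it does not cross itself in the sample, its directions span at most $\theta$ times the number of pins. It is single-valued when this product is less than $\pi/2$. Hence $\rho\to0$ when $\theta L^2\to0$, while $\rho\to1$ when $L\to\infty$ at fixed $\theta$. The crossover length is finite for every $\theta>0$ and diverges as $\theta\to0$.

\section{Conclusions}
\label{sec:conclusions}

We have shown that a thin wall among isotropic point pins has no directed critical phase. For every pin strength, and in any of the smooth random-bond backgrounds considered, the critical wall is fractal and has overhangs on the scale of the sample. For this model, that proves the restoration of orientational symmetry proposed in Ref.~\cite{KFR}, and the part of the conjecture of Ref.~\cite{Grassberger} that excludes self-affine critical lines. We have also shown that overhangs are needed to pin the wall near $\hd$, and that their size grows at least as the inverse distance to the threshold.

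The mechanism is cooperative. A ring of weak pins can turn a barrier through any angle, at a probability cost that is independent of the scale. If barriers were nearly straight at large scales, they would cross often enough to pay this cost. The wall would then be pinned above its own threshold.

Three limits of the result should be kept in mind. First, the proof needs the point pins. Lemma~\ref{lem:glue} uses the fact that a barrier helped by a ring must touch it, and this fails for purely smooth disorder or for a diffuse wall. Second, we prove $\delta>0$ but do not identify the percolation exponents. Third, $q$ is extremely small for weak pins, so our constants do not give a power law for the crossover length. These three questions remain open.

\appendix

\section{Control of weak and strong fields}

With $k$ fixed, we choose $w_0$ and $h_0>0$ so that $p_{\hm}(w)<3/4$ for all $w\geq w_0$, and $p_{h_0}(w_0)\geq3/4$. These two facts give $h_0\le h_W\le\hm$.

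{\it Strong fields.} At $h=\hm$, (D1) and (\ref{eq:barrier}) give $\kappa>2\pi$. We claim that a part of a barrier with no right turn has diameter at most $1/2$.

Take two of its points that realize the diameter, and keep the arc between them. Extend this arc by two outward rays along the line through the points. The extended curve is simple and has the same direction at both ends, so its total turning is zero. Each of the two new corners turns by at most $\pi/2$, so the arc itself turns by at most $\pi$. It also turns by at least $2\pi$ times its length. This proves the claim.

A tube crossing therefore passes through a sequence of $t=\lfloor2kw\rfloor-2$ distinct pins, with consecutive pins at distance at most $1/2$. The expected number of such sequences starting in the tube is at most $2kw^2(\pi/4)^{t-1}$. This is less than $3/4$ for all large $w$.

{\it Weak fields.} Let $D(\mathbf r,\mathbf r')$ be the infimum of $\int\sigma\,ds$ over paths from $\mathbf r$ to $\mathbf r'$. By the subadditive ergodic theorem and (D2), the ratio $D(\mathbf r,\mathbf r')/|\mathbf r-\mathbf r'|$ tends in probability to a constant $\mu\geq1/K$ as the separation grows. The constant does not depend on the direction.

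The function $D$ is $K$-Lipschitz in each argument. A finite net of points then shows that $D-\mu|\mathbf r-\mathbf r'|=o(w)$ in probability, uniformly on the rectangle
\begin{equation}
R=[-w,(k+1)w]\times[-w/2,w/2].
\end{equation}
Let $e=(kw,0)$ and $e'=(0,0)$. Each $\mathbf r\in\partial R$ satisfies $|e-\mathbf r|+|\mathbf r-e'|\geq(k+c)w$. So, if $w=w_0$ is large, the following holds with probability at least $3/4$: every path from $e$ to $e'$ that touches $\partial R$ has $\int\sigma\,ds>D(e,e')+1$.

On this event, minimize $\int(\sigma\,ds+h\,y\,dx)$ over paths in $R$ from $e$ to $e'$. The second term is at most $hKw_0/2$ times the first in absolute value, and $D(e,e')\le Kkw_0$. Take $h=2h_0$ with $h_0>0$ small, depending only on $K$, $k$ and $w_0$. Then a minimizer exists and has $\int\sigma\,ds\le D(e,e')+1$, so it avoids $\partial R$. It has no loops, because the integrand is positive.

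Its Euler-Lagrange equation is $\sigma\kappa+\mathbf n\cdot\nabla\sigma=2h_0$. It is thus a wall at rest, and it crosses the tube $[0,kw_0]\times(-w_0,w_0)$. A nearby analytic curve is a barrier at field $h_0$ that also crosses the tube. Hence $p_{h_0}(w_0)\geq3/4$.

\end{document}
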